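\documentclass[11pt,reqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\P{\mathbb P}\def\E{\mathbb E}\def\eps{\varepsilon}
\def\cZ{\mathcal Z}\def\cL{\mathcal L}\def\cD{\mathcal D}\def\cR{\mathcal R}
\def\oo{\mathfrak o}\def\reg{\mathrm{reg}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\begin{document}
\title{Near-critical exponents and scaling functions\\ on Fortuin--Kasteleyn weighted planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study random planar maps weighted by the Fortuin--Kasteleyn model as the temperature crosses its critical value. For every real $q\in(0,4)$ and every vertex weight, we prove that the specific heat, magnetisation and susceptibility exponents are
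$$\alpha=\frac{8-2\kappa'}{8-\kappa'},\qquad \beta=\frac12,\qquad \gamma=\frac{\kappa'}{8-\kappa'},$$
where $\kappa'$ is the SLE parameter of the model. For maps with $n$ edges the critical window has width $n^{\kappa'/8-1}$. We compute the limits of the partition function and of the mean cluster size throughout this window, and the near-critical law of the length of a loop. The scaling functions are explicit and depend only on $q$. The exponents are those predicted by the KPZ formula.
\end{abstract}

\tableofcontents

\section{Introduction}

A statistical mechanics model on a random surface changes the geometry of the surface, and the surface in turn changes the critical exponents of the model. Knizhnik, Polyakov and Zamolodchikov \cite{KPZ} predicted the new exponents from the Euclidean ones. The first test of their formula was the solution of the Ising model on random maps \cite{BK}, which describes the behaviour \emph{near} the critical temperature: the order of the transition, the vanishing of the magnetisation and the divergence of the susceptibility.

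We consider these questions for the whole Fortuin--Kasteleyn (FK) family. Let $\mathbf m$ be a planar map with $n$ edges and $V$ vertices, rooted at a corner. Let $\mathbf t$ be a subset of its edges, called open, and let $c(\mathbf t)$ be the number of open clusters, isolated vertices included. Fix $q\in(0,4)$ and a vertex weight $w>0$. For $v>0$ set
\begin{equation}\label{FK}
\P\big((M_n,T_n)=(\mathbf m,\mathbf t)\big)=\frac1{Z_n(v)}\,w^{V-1}q^{c(\mathbf t)-1}v^{|\mathbf t|}.
\end{equation}
Given $M_n$, the set $T_n$ is an FK configuration with edge parameter $v/(1+v)$. For integer $q$ and $w=1$ this is the $q$-state Potts model on planar maps at inverse temperature $\log(1+v)$.

The self-dual point $w=1/\sqrt q$, $v=\sqrt q$ is well understood. Sheffield \cite{She} encoded it by a random word and found the scaling limit of the associated walk. Berestycki, Laslier and Ray \cite{BLR} obtained the length and area exponents of its loops, and Gwynne, Mao and Sun \cite{GMS,GS} obtained scaling limits for loops and the exponent of $Z_n$. Exact computations for $q\le4$ appear in \cite{BD,DHPW}. The recent preprints \cite{OA1,OA2} give convergence to Liouville quantum gravity, in the metric sense and under uniformisation.

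To our knowledge, rigorous near-critical results have been confined to special values of $q$ for which the generating functions are algebraic \cite{BBM1}. See \cite{BCM,Men} for percolation, \cite{CT,AM} for the Ising model and \cite{BN} for the three-state Potts model, all on triangulations. For general $q$ there are differential equations \cite{BBM2}, a computation of the critical line \cite{BBG2}, and predictions from matrix models \cite{Daul,ZJ}. Our aim is to describe the transition for every real $q\in(0,4)$.

\subsection{Main results}

Define $\nu\in(0,1/2)$ by $\sqrt q=2\cos\pi\nu$, and put
$$\kappa'=\frac4{1-\nu},\qquad \rho=\frac{\nu}{1-\nu}=\frac{\kappa'}4-1,\qquad \alpha=-\frac{2\rho}{1-\rho}=\frac{8-2\kappa'}{8-\kappa'},\qquad\gamma=1-\alpha .$$
The function $\varphi(\eps)=\nu\cot\nu\eps-\cot\eps$ has positive derivative on $(0,\pi)$ and increases from $0$ to $\infty$. Hence there is a unique $\eps=\eps_c\in(0,\pi)$ solving the first equation below, and the second defines $v_c$:
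\begin{equation}\label{crit}
w=\frac1{\sqrt q}\,\frac{\sin\nu(\pi-\eps)}{\sin\nu\eps}\,\frac{\varphi(\pi-\eps)}{\varphi(\eps)},\qquad\qquad v_c=\sqrt q\,\frac{\sin\nu(\pi-\eps_c)}{\sin\nu\eps_c}.
\end{equation}
The self-dual point corresponds to $\eps_c=\pi/2$. Let $|C_n|$ be the number of vertices in the open cluster of the root vertex. Constants may depend on $q$ and $w$.

\begin{thm}\label{T:exp}
There are $c_1,c_2>0$ and a function $f_\reg$, analytic near $v_c$, with the following property. Put $\lambda=c_1(v-v_c)$. For $v\neq v_c$ close enough to $v_c$ the limits below exist, and as $v\to v_c$,
\begin{align}
f(v)&:=\lim_{n}\tfrac1n\log Z_n(v)=f_\reg(v)-\Big(\frac{1-\rho}{\rho}+o(1)\Big)|\lambda|^{2-\alpha},\label{alpha}\\
m(v)^2&:=\lim_n\tfrac1n\E|C_n|\sim2c_2\,\lambda &&(v>v_c),\label{beta}\\
\chi(v)&:=\lim_n\E|C_n|\sim \frac{1-\rho}{8}\,c_2\,|\lambda|^{-\gamma} &&(v<v_c).\label{gamma}
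\end{align}
\end{thm}

For integer $q\ge2$, $\E|C_n|$ is the sum over vertices of the normalised spin correlation with the root. So $\chi$ is the susceptibility, and $m$ is the magnetisation defined through long-range order. Its exponent is $\beta=1/2$ for every $q$.

The next theorem describes the crossover between the two phases at finite $n$. It involves the entire functions
$$\Phi_s(\ell)=\sum_{k\ge0}\frac{(-\ell^2/\rho)^k}{k!\,\Gamma(s-k\rho)}.$$
We have $\Phi_{1-\rho}>0$ on $\mathbb R$. Indeed, for $x=\ell^2/\rho>0$ it equals $\rho^{-1}x^{-1-1/\rho}g(x^{-1/\rho})$, where $g$ is the positive stable density with Laplace transform $e^{-s^\rho}$ \cite[XVII.6]{Fel}.

\begin{thm}\label{T:win}
There is $c_3>0$ such that, if $v=v_n$ satisfies $n^{1-\kappa'/8}\lambda\to\ell\in\mathbb R$, then
$$Z_n(v_n)\sim c_3\,e^{nf_\reg(v_n)}\,n^{-1-\kappa'/4}\,\Phi_{1-\rho}(\ell),\qquad\quad
\frac{\E|C_n|}{n^{\kappa'/8}}\longrightarrow c_2\Big(\ell+\frac{\Phi_{(1-\rho)/2}(\ell)}{\Phi_{1-\rho}(\ell)}\Big).$$
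\end{thm}

Primal and dual clusters are separated by loops. Let $\mathsf L_n$ be the length of the loop through the root corner (see Section \ref{S:model}). We write $K_\nu$ for the modified Bessel function.

\begin{thm}\label{T:loop}
For $v\ne v_c$ close to $v_c$, the limit $\pi_v(k)=\lim_n\P(\mathsf L_n=k)$ exists. There are $c_4,c_5>0$ such that, with $\Lambda=c_4|\lambda|^{-\gamma}$, if $v\to v_c$ and $k/\Lambda\to x\in(0,\infty)$, then
$$\pi_v(k)\sim c_5\,\Lambda^{-8/\kappa'}\big(K_\nu(x)^2+K_{1-\nu}(x)^2\big).$$
\end{thm}

As $x\to0$ the right-hand side is of order $k^{-8/\kappa'}$, which matches the exponent of \cite{BLR} for the root loop at the self-dual point. As $x\to\infty$ it decays exponentially.

\begin{remark}
We start from the functional equations of Borot, Bouttier and Guitter \cite{BBG2}, who also solved them by elliptic functions and used them to locate the critical line. The elliptic method goes back to Eynard and Kristjansen \cite{EK}. The idea of reading off the transition from an equation of state, or string equation, comes from physics: see \cite{BK}, and \cite{Kos} for the $O(n)$ model. The work done here is to prove that the explicit solution counts maps all the way to the singularity, to derive a string equation with convergent error terms, and to extract coefficients uniformly in the temperature.
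\end{remark}

\begin{remark}
For $q=2$ we get $(\alpha,\beta,\gamma)=(-1,\frac12,2)$, as in \cite{BK}. For $q=3$ we get $(-\frac12,\frac12,\frac32)$, and for $q=1$ we get $(-2,\frac12,3)$. Formula \eqref{alpha} shows that $f$ is singular at $v_c$ unless $2-\alpha$ is an even integer. Some exception is necessary, since $Z_n(v)=(1+v)^nZ_n(0)$ when $q=1$. In that case $\Phi_{1/2}(\ell)=e^{-\ell^4}/\sqrt\pi$, in agreement with \eqref{alpha}. Our results concern a neighbourhood of $v_c$, and we do not construct a near-critical limit of the surface itself.
\end{remark}

\subsection{Correlation length, KPZ formula and dimension of CLE}

\textbf{KPZ formula.} A quantum exponent $\Delta$ corresponds to the Euclidean exponent
$$x=\frac4{\kappa'}\Delta^2+\Big(1-\frac4{\kappa'}\Big)\Delta .$$
The comparisons below are consistency checks and are not used in the proofs.

\paragraph{Temperature.} The window of Theorem \ref{T:win} has width $n^{-(1-\Delta)}$ with $\Delta=\kappa'/8$. This gives $x=3\kappa'/16-1/2$, and so a Euclidean correlation length exponent $1/(2-2x)=8/(24-3\kappa')$. That is the Coulomb gas prediction \cite{Nie}. It equals $4/3$ for percolation and $1$ for the Ising model.

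\paragraph{Clusters and loops.} Writing $\E|C_n|\approx n^{1-2\Delta}$ gives $\Delta=(8-\kappa')/16$. The Euclidean dimension $2-2x=2-(8-\kappa')(3\kappa'-8)/(32\kappa')$ is that of the $\mathrm{CLE}_{\kappa'}$ gasket \cite{MSW}. Finally, the correlation volume is $|\lambda|^{\alpha-2}$, and $\Lambda$ is of the order of its power $\kappa'/8$. This is the relation between length and area in \cite{BLR}.

\section{Background and setup}

\subsection{The FK model with general weights}\label{S:model}

Let $V^\dagger$ be the number of faces, let $\mathbf t^\dagger$ consist of the duals of the closed edges, and put $u=q/v$. Give $(\mathbf m,\mathbf t)$ the weight
\begin{equation}\label{wt}
a^{V-1}\,b^{V^\dagger-1}\,u^{c(\mathbf t)-1}\,v^{c(\mathbf t^\dagger)-1}.
\end{equation}
Duality exchanges $(a,u)$ with $(b,v)$. Euler's formula gives $c(\mathbf t^\dagger)-1=|\mathbf t|-V+c(\mathbf t)$. Hence on the \textbf{ray} $(a,b)=(wvz,z)$, the weight \eqref{wt} is $z^n$ times the unnormalised weight in \eqref{FK}.

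Let $\cZ(a,b)$ be the total weight, the one-point map included, and let $\cZ^\bullet$ be the same sum weighted by the size of the root cluster. On the ray,
$$\cZ=\sum_nZ_nz^n,\qquad \cZ^\bullet=\sum_nZ_n\,\E|C_n|\,z^n .$$
Let $z_c(v)$ be their common radius of convergence. For fixed $v$, let $\cD\subset(0,\infty)^2$ be the interior of the set where $\cZ<\infty$. It contains all small $(a,b)$, is stable under decreasing $a$ and $b$, and is convex in logarithmic coordinates.

Join each dual vertex to the corners of its face, and draw $\mathbf t$ and $\mathbf t^\dagger$. This cuts the sphere into $2n$ triangles. Each has one side in $\mathbf t$ (a primal triangle) or in $\mathbf t^\dagger$ (a dual triangle). The loops pass from triangle to triangle through the other two sides, and the length of a loop is the number of triangles it visits. Let $\cL_k$ be the total weight of the configurations whose root loop has length $k$.

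\subsection{The gasket decomposition}

Let $F_j$ be the total weight of the configurations whose root face has degree $j$ and is bounded by open edges only, with $F_0=1$. Let $F_j^\bullet$ be the same sum weighted by the size of the root cluster, and let $F_j^\dagger$ be the dual of $F_j$. Inserting an open self-loop at the root corner shows that
\begin{equation}\label{F1}
F_1=vb\,\cZ,\qquad F_1^\bullet=vb\,\cZ^\bullet,\qquad F_1^\dagger=ua\,\cZ .
\end{equation}
We use the following result on undecorated maps.

\begin{lemma}[One-cut lemma, \cite{BBG1,BDG}]\label{L:one}
Weight planar maps by $a>0$ per edge and $g_j\ge0$ per non-root face of degree $j$. Let $F_j$ be the total weight of maps with root face of degree $j$, and $F_j^\bullet$ that of such maps with a marked vertex. Assume these are finite. Then $W(x)=\sum_jF_jx^{-j-1}$ is the Stieltjes transform of a probability measure whose support is an interval $[e^-,e^+]$. The function $W$ is continuous up to each side of this interval, and on it
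$$W(x+i0)+W(x-i0)=x/a-\sum_{j\ge1}g_jx^{j-1}.$$
Moreover $\sum_jF_j^\bullet x^{-j-1}=\big((x-e^-)(x-e^+)\big)^{-1/2}$.
\end{lemma}

In particular $e^-+e^+=2F_1^\bullet\ge0$, and the endpoints are continuous functions of $F_1^\bullet$ and $F_2^\bullet$. The next lemma is the nested loop decomposition of \cite{BBG2} in our normalisation.

\begin{lemma}\label{L:eq}
Let $(a,b)\in\cD$. There are probability measures $\varrho_1,\varrho_2$, with supports $[e_i^-,e_i^+]$ and moments $F_j$ and $F_j^\dagger$ respectively, such that $e_1^++e_2^+<1$ and
\begin{equation}\label{Lk}
\cL_k=\iint(x+x')^k\varrho_1(dx)\varrho_2(dx').
\end{equation}
The functions $X_1(x)=a\int\frac{\varrho_1(ds)}{x-s}$ and $X_2(x)=b\int\frac{\varrho_2(ds)}{x-s}$ satisfy
\begin{equation}\label{RH}
\begin{aligned}
X_1(x+i0)+X_1(x-i0)+vX_2(1-x)&=x&&\text{on }[e_1^-,e_1^+],\\
X_2(x+i0)+X_2(x-i0)+uX_1(1-x)&=x&&\text{on }[e_2^-,e_2^+].
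\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Take a configuration counted by some $F_i$, and a non-root face of its root cluster, of degree $j$. The loop running along this face visits $j$ primal triangles and some number $k\ge0$ of dual ones. Starting from a given primal triangle, they can be ordered in $\binom{j+k-1}{k}$ ways. Contracting the root side of the loop to a vertex leaves an arbitrary configuration counted by $F_k^\dagger$. In the original map it carries an extra factor $bv$, for its first face and its first dual cluster. By Euler's formula, the root cluster is therefore weighted as in Lemma \ref{L:one}, with
$$g_j=\frac{bv}a\sum_k\binom{j+k-1}kF_k^\dagger .$$
The hypotheses hold because $F_j\le\cZ$ and $F_j^\bullet\le\cZ^\bullet$. This and its dual give $\varrho_1$ and $\varrho_2$.

Cutting along the root loop in the same way gives $\cL_k=\sum_j\binom kjF_jF_{k-j}^\dagger$, which is \eqref{Lk}. Since $\sum_k\cL_k=\cZ<\infty$, we get $e_1^++e_2^+\le1$. Maps counted by $F_j$ have at least $j/2$ edges, so $e_1^+=\limsup F_j^{1/j}$ increases strictly along rays, and likewise $e_2^+$. As $\cD$ is open, the inequality is strict. Finally $\sum_jg_jx^{j-1}=(v/a)X_2(1-x)$, which gives \eqref{RH}.
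\end{proof}

\section{Reduction to a string equation}

In this section we state a local description of the generating functions and deduce the main results from it. The description is proved in Section \ref{S:est}. On the ray, put
$$Y=z\partial_z(z^2\cZ),\qquad Y^\bullet=z\partial_z(z\cZ^\bullet).$$
We use a small parameter $\sigma>0$, and write
$$U=\sigma^{-\alpha},\qquad \zeta=\sigma^{2-\alpha}=U\sigma^2,\qquad\text{so that}\quad U=\zeta^\rho,\quad\sigma=\zeta^{(1-\rho)/2}.$$
Each occurrence of $\oo$ stands for a convergent power series in $(U,\sigma,\lambda)$ with real coefficients and no constant term.

\begin{thm}\label{T:string}
There are positive constants $\delta,c_1,c_4,c_Y,c_\bullet,c_L$, an analytic function $z_\reg(v)>0$, and a function $Y_\reg(z,v)$ analytic near $(z_*,v_c)$, where $z_*=z_\reg(v_c)$, such that the following holds for small $\lambda=c_1(v-v_c)$. Define $z$ as a function of $\sigma$ by an equation of the form
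\begin{equation}\label{string}
\mu:=1-\frac z{z_\reg(v)}=\zeta(1+\oo)-\frac{\lambda^2}\rho\,U(1+\oo).
\end{equation}
For $\lambda\ne0$, let $\sigma_c\sim|\lambda|$ be the simple zero of $\partial_\sigma\mu$ near $|\lambda|$. For $\lambda=0$, let $\sigma_c=0$.
\begin{enumerate}
\item[(i)] For $\sigma_c<\sigma<\delta$ we have $z<z_c(v)$ and
\begin{equation}\label{YY}
Y=Y_\reg(z,v)-c_YU(1+\oo),\qquad Y^\bullet=\frac{c_\bullet(1+\oo)}{\sigma(1+\oo)-\lambda(1+\oo)}.
\end{equation}
\item[(ii)] If $\lambda>0$, the denominator in \eqref{YY} vanishes at $\sigma_c$.
\item[(iii)] If $\lambda\ne0$, each $\cL_k$ continues analytically in $\sigma$ to the disc $|\sigma-|\lambda||<\delta|\lambda|$. If $\lambda\to0$ and $k|\lambda|^\gamma$ converges in $(0,\infty)$, then uniformly on this disc, with $\varpi=k\sigma^\gamma/c_4$,
$$\cL_k=c_Lk^{-2}\Big(\zeta K_{1-\nu}(\varpi)^2-\lambda^2UK_\nu(\varpi)^2+o(|\lambda|^{2-\alpha})\Big).$$
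\end{enumerate}
\end{thm}

Let us explain why $\sigma_c$ exists. If every $\oo$ is set to zero, then
\begin{equation}\label{dmu}
\partial_\sigma\mu=\rho^{-1}(\sigma^2-\lambda^2)\,\partial_\sigma U .
\end{equation}
As $\lambda\to0$, each $\oo$ tends to zero uniformly for $\sigma/|\lambda|$ in a complex neighbourhood of $1$. By Cauchy's estimates the simple zero persists, and derivatives at $\sigma_c$ may be computed to leading order with $\oo=0$.

We also need to exclude other singularities on the circle of convergence. The following is proved in Appendix \ref{A}.

\begin{lemma}\label{L:aper}
On the ray, $F_j$, $F_j^\bullet$ and $F_j^\dagger$ are analytic at every $z\ne z_c(v)$ with $|z|=z_c(v)$. For each $\delta_1>0$ there is $\delta_2>0$ such that, for $|v-v_c|<\delta_2$, the functions $F_1$ and $F_1^\bullet$ are analytic and uniformly bounded on
$$\{z:\ |z|<z_c(v_c)+\delta_2,\ |z-z_c(v_c)|>\delta_1\}.$$
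\end{lemma}

By \eqref{F1} and \eqref{Lk}, the first assertion applies to $Y$, $Y^\bullet$ and $\cL_k$, and the second to $Y$ and $Y^\bullet$.

\paragraph{Proof of Theorem \ref{T:exp}.}
For $\lambda=0$, \eqref{YY} shows that $Y^\bullet\to\infty$ as $\sigma\downarrow0$, so $z_c(v_c)=z_*$. Now fix a small $\lambda\ne0$. At $\sigma_c$ we have $\partial_\sigma z=0$ and $\partial_\sigma Y\ne0$. So $Y$ is singular there, and $z_c(v)=z(\sigma_c)$. Since $\mu(\sigma_c)\sim(1-1/\rho)|\lambda|^{2-\alpha}$, the function $-\log z_c(v)$ has the expansion \eqref{alpha}, with $f_\reg=-\log z_\reg$.

Near $z_c$, $\sigma-\sigma_c$ is an analytic function of $\sqrt{1-z/z_c}$, with leading coefficient $(1+o(1))\sqrt{2/\mu''}$. Here primes denote $\sigma$-derivatives at $\sigma_c$, and $o(1)$ refers to $\lambda\to0$. By Lemma \ref{L:aper}, the transfer theorem \cite[Chapter VI]{FS} applies. It shows that $[z^n]Y$ is asymptotic to a positive multiple of $n^{-3/2}z_c^{-n}$, so $f=-\log z_c$. Note also that
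\begin{equation}\label{ratio}
\E|C_n|\sim[z^{n+1}]Y^\bullet\big/[z^{n+2}]Y .
\end{equation}
Set $c_2=z_*c_\bullet/(\rho c_Y)$. If $\lambda<0$, then $Y^\bullet$ is analytic in $\sigma$ at $\sigma_c$, and \eqref{ratio} converges to
$$z_c\,\frac{(Y^\bullet)'}{Y'}\sim z_*\,\frac{c_\bullet/(4\lambda^2)}{c_Y\,|\alpha|\,|\lambda|^{-\alpha-1}}=\frac{1-\rho}8\,c_2|\lambda|^{-\gamma}.$$
If $\lambda>0$, then by (ii) $Y^\bullet$ has a simple pole at $\sigma_c$, with residue $c_\bullet(1+o(1))$. The coefficients of $(1-x)^{-1/2}$ and $-(1-x)^{1/2}$ have ratio $2n-1$. So \eqref{ratio}, divided by $n$, converges to $(1+o(1))z_*c_\bullet\mu''/(c_YU')$. By \eqref{dmu} this is $(2+o(1))c_2\lambda$. \qed

\paragraph{Proof of Theorem \ref{T:win}.}
Take $R$ large and $\delta_0$ small, and consider the $\mu\neq0$ with
$$|\arg\mu|\le3\pi/4,\qquad R|\lambda|^{2-\alpha}\le|\mu|\le\delta_0 .$$
By Rouch\'e's theorem, \eqref{string} has a unique solution $\zeta$ with $|\zeta/\mu-1|<1/10$. It is analytic in $\mu$, and for $\mu>0$ it has $\sigma>\sigma_c$. So \eqref{YY} continues $Y$ and $Y^\bullet$ to this sector. There $Y-Y_\reg=O(|\mu|^\rho)$ and $Y^\bullet=O(|\mu|^{-(1-\rho)/2})$.

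Apply Cauchy's formula on the following contour. It consists of the arc $|\mu|=R'/n$, with $R'>R|\ell|^{2-\alpha}$, and the two half-lines $\arg\mu=\pm3\pi/4$, and it is closed by an arc of a fixed circle slightly larger than $|z|=z_*$. The sector and Lemma \ref{L:aper} show that this is legitimate, and that the outer arc contributes an exponentially small amount relative to $z_\reg^{-n}$. The same is true of $Y_\reg$, whose integral can be moved to the outer circle.

On the rest of the contour put $\mu=s/n$. Then $(1-s/n)^{-n}\to e^s$, with a bound $Ce^{-c|s|}$. Also $n\zeta\to\hat\zeta$, where $s=\hat\zeta-\ell^2\hat\zeta^\rho/\rho$. Write $\hat\sigma=\hat\zeta^{(1-\rho)/2}$, so that $ds=(1-\ell^2/\hat\sigma^2)\,d\hat\zeta$. Dominated convergence gives
\begin{align*}
z_\reg^nn^{1+\rho}[z^n]Y&\to-\frac{c_Y}{2\pi i}\int e^s\hat\zeta^\rho\,ds=\frac{\rho c_Y}{2\pi i}\int e^{s}\hat\zeta^{\rho-1}d\hat\zeta=\rho c_Y\Phi_{1-\rho}(\ell),\\
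z_\reg^nn^{(1+\rho)/2}[z^n]Y^\bullet&\to\frac{c_\bullet}{2\pi i}\int\frac{e^s\,ds}{\hat\sigma-\ell}=\frac{c_\bullet}{2\pi i}\int e^s\Big(\frac1{\hat\sigma}+\frac\ell{\hat\sigma^2}\Big)d\hat\zeta=c_\bullet\big(\Phi_{(1-\rho)/2}(\ell)+\ell\,\Phi_{1-\rho}(\ell)\big).
\end{align*}
The last step in each line comes from expanding $\exp(-\ell^2\hat\zeta^\rho/\rho)$ and using Hankel's formula for $1/\Gamma$. Since $2+\rho=1+\kappa'/4$ and $(1+\rho)/2=\kappa'/8$, the theorem follows from \eqref{ratio}. \qed

\paragraph{Proof of Theorem \ref{T:loop}.}
The coefficients of $\cL_k$ are bounded by those of $\cZ$, so $z\partial_z\cL_k$ stays bounded as $\sigma\downarrow\sigma_c$. By (iii) it is thus analytic in $\sigma$ at $\sigma_c$. The transfer theorem shows that $\pi_v(k)$ exists and equals $z_c^2\,(z\partial_z\cL_k)'/Y'$.

By uniform convergence on the disc, we may compute with the main term in (iii). Let $\mathsf D=\varpi\partial_\varpi$. Both $\zeta$ and $U$ are multiples of powers of $\varpi$, with exponents $2-2\nu$ and $2\nu$ respectively. We also have
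$$(\varpi^\nu K_\nu)_\varpi=-\varpi^\nu K_{1-\nu},\qquad(\varpi^{1-\nu}K_{1-\nu})_\varpi=-\varpi^{1-\nu}K_\nu .$$
To leading order, therefore,
$$\mathsf D\cL_k=-2c_Lk^{-2}\varpi K_\nu K_{1-\nu}\,(\zeta-\lambda^2U),\qquad \mathsf D\mu=2(1-\nu)(\zeta-\lambda^2U).$$
Take the quotient on a circle around $\sigma_c$, and extend the estimate inside by the maximum principle. This gives
$$z\partial_z\cL_k\sim\frac{c_L\,\varpi K_\nu K_{1-\nu}}{(1-\nu)k^2},\qquad \mathsf D(z\partial_z\cL_k)\sim-\frac{c_L\,\varpi^2(K_\nu^2+K_{1-\nu}^2)}{(1-\nu)k^2}.$$
Finally $\mathsf DY\sim-2\nu c_YU$. At $\sigma_c$ we have $\varpi\sim k/\Lambda$, and $U$ is asymptotic to a constant times $\Lambda^{-2\nu}$. Since $2-2\nu=8/\kappa'$, the result follows. \qed

\section{Estimates for the resolvents}\label{S:est}

We now prove Theorem \ref{T:string}.

\subsection{Sketch of argument}

The equations \eqref{RH} involve two cuts, $[e_1^-,e_1^+]$ and $[1-e_2^+,1-e_2^-]$, and the critical point is where they touch. The solution is elliptic, with a period $2iL$ that diverges as the gap closes. It depends on $L$ through two small numbers,
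$$P=e^{-2\nu L},\qquad Q=e^{-2(1-\nu)L}.$$
The main observation is that it is analytic in $P$ and $Q$ when these are treated as independent variables. At $Q=0$ and at the critical temperature it does not depend on $P$, and $P$ first affects $z$ at order $\lambda^2$. Restoring the relation $P=Q^\rho$ then gives \eqref{string}. To know that the formulas still count maps near the critical point, we join that point to the region of small weights by a path free of singularities.

\subsection{Exact solution}

Let $\theta=\pi\nu$. Define $\eta\in(0,\theta)$ and $\eta'=\theta-\eta$ by
$$v=\sqrt q\,\frac{\sin\eta'}{\sin\eta},\qquad\text{so that}\qquad u=\sqrt q\,\frac{\sin\eta}{\sin\eta'}.$$
Thus $v$ is a decreasing function of $\eta$. Put $I=\sin\eta\sin\eta'/\sin\theta$. For $(a,b)\in\cD$, let
$$\Psi(x)=\frac{e^{i\theta}x\sin\eta-(1-x)\sin\eta'}{\sin\theta}-2i\Big(X_1(x)\sin\eta+e^{i\theta}X_2(1-x)\sin\eta'\Big),$$
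and write $\Psi^*(x)=\overline{\Psi(\bar x)}$. The equations \eqref{RH} say that
\begin{equation}\label{jump}
\Psi(x\pm i0)=\Psi^*(x\mp i0)\ \text{ on the first cut},\qquad \Psi(x\pm i0)=e^{2i\theta}\Psi^*(x\mp i0)\ \text{ on the second}.
\end{equation}
Using \eqref{F1} and $\sin\eta'+e^{i\theta}\sin\eta=e^{i\eta}\sin\theta$, we find at infinity
\begin{equation}\label{infty}
e^{-i\eta}\Psi=x+d_0+d_1x^{-1}+d_2x^{-2}+\cdots,
\end{equation}
where $d_0=-e^{-i\eta}\sin\eta'/\sin\theta$ has imaginary part $I$, and
\begin{align}
d_1&=-2(a\sin^2\eta+b\sin^2\eta')-i(a\sin2\eta-b\sin2\eta'),\label{d1}\\
\Im d_2&=-2ab\,\cZ\sin2\theta+b\sin2\eta'.\label{d2}
\end{align}
The map $(a,b)\mapsto d_1$ is a real-linear bijection.

We need two special functions:
\begin{align*}
H(y)&=e^{i\nu y}\Big[\tfrac12\cot\tfrac y2-\tfrac i2-i\sum_{m\ge1}\Big(\frac{P^m}{1-(PQ)^me^{iy}}-\frac{Q^me^{-iy}}{1-(PQ)^me^{-iy}}\Big)\Big],\\
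G(y)&=\tfrac12\cot\tfrac y2-i\sum_{m\ge1}\Big(\frac{(PQ)^me^{iy}}{1-(PQ)^me^{iy}}-\frac{(PQ)^me^{-iy}}{1-(PQ)^me^{-iy}}\Big).
\end{align*}
The first is the sum of the translates of $ie^{i\nu y}/(e^{iy}-1)$ by $2iL\mathbb Z$. It has period $2iL$, and $H(y+2\pi)=e^{2i\theta}H(y)$. We call a function with these two properties \textbf{twisted}. Also $H(-y)=-\overline{H(\bar y)}$. The function $G$ is odd, has period $2\pi$, and satisfies $G(y+2iL)=G(y)-i$. Modulo the periods, both have a single pole, simple with residue $1$, at $0$. By Liouville's theorem, a twisted function without poles is zero.

Expanding the geometric series gives, for $|\Im y|<L$,
\begin{equation}\label{Four}
H(iL+y)=-\frac i2\sum_{j\in\mathbb Z}\frac{e^{i(\nu+j)y}}{\sinh(\nu+j)L},\qquad G(iL+y)=-\frac i2+\sum_{j\ge1}\frac{\sin jy}{\sinh jL}.
\end{equation}

For $L>0$ and $\eps\in(0,\pi)$, define $C_0$ and $C_1$ by
$$H(h)-e^{-2i\eta}H(h+2\eps)-G(h)+G(h+2\eps)=C_0+C_1h+O(h^2),$$
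and let $N=\Im C_0$. When $N\ne0$, put $r=I/N$, $x_0=r\Re C_0-\Re d_0$, and
\begin{equation}\label{sol}
x(y)=x_0+r\big(G(y-\eps)-G(y+\eps)\big),\qquad \Psi(y)=r\big(e^{i\eta}H(y-\eps)-e^{-i\eta}H(y+\eps)\big).
\end{equation}
Near $y=\eps$ these satisfy \eqref{infty}, with the prescribed $d_0$ and with
\begin{equation}\label{E}
d_1=I^2C_1/N^2 .
\end{equation}
Let $E(L,\eps)$ be the pair $(a,b)$ determined by \eqref{d1} and \eqref{E}.

\begin{lemma}\label{L:sol}
For fixed $\eta$ there is a continuous map $\Theta:\cD\to(0,\infty)\times(0,\pi)$ such that, with $(L,\eps)=\Theta(a,b)$, the function $\Psi$ is given by \eqref{sol} with $r>0$. In particular $E\circ\Theta$ is the identity. The half-periods $y=0,\,iL,\,\pi+iL,\,\pi$ correspond to $x=e_1^-,\,e_1^+,\,1-e_2^+,\,1-e_2^-$.
\end{lemma}

\begin{proof}
The complement of the two cuts in the Riemann sphere is conformally a cylinder $\{0<\Re y<\pi\}/2iL\mathbb Z$. Normalise the map so that $y=0$ corresponds to $e_1^-$. Then $\infty$ corresponds to a real point $\eps\in(0,\pi)$. By reflection, $x(y)$ is an even elliptic function with simple poles at $\pm\eps$ and residue $r>0$ at $\eps$. So it has the form in \eqref{sol}.

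By \eqref{jump}, $\Psi$ extends meromorphically with $\Psi(-y)=\overline{\Psi(\bar y)}$, and it is twisted. Its residues at $\pm\eps$ are $\pm re^{\pm i\eta}$, so it too has the form in \eqref{sol}. Comparing with \eqref{infty} gives $d_0=rC_0-x_0$ and $d_1=r^2C_1$, which identifies $r$ and $x_0$. The map $\Theta$ is continuous because the endpoints are.
\end{proof}

Put $J(y)=e^{i\eta}H'(y-\eps)-e^{-i\eta}H'(y+\eps)$, so that $\Psi'=rJ$. Call $(L,\eps)$ \textbf{regular} if $J\neq0$ at all four half-periods. The next lemma is a variational formula of Rauch type. A dot denotes the derivative along a curve in $(L,\eps)$, with $\eta$ fixed and $N\ne0$.

\begin{lemma}\label{L:var}
We have
\begin{equation}\label{var}
x'\dot\Psi-\Psi'\dot x=-e^{i\eta}\dot d_1H(y-\eps)-e^{-i\eta}\overline{\dot d_1}\,H(y+\eps).
\end{equation}
If $e$ is the endpoint corresponding to a half-period $y$, then
\begin{equation}\label{Rauch}
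rJ(y)\,\dot e=e^{i\eta}\dot d_1H(y-\eps)+e^{-i\eta}\overline{\dot d_1}\,H(y+\eps).
\end{equation}
The differential of $E$ is invertible at regular points.
\end{lemma}

\begin{proof}
The left side of \eqref{var} is twisted: under $y\mapsto y+2iL$ the two terms containing $\dot L$ cancel. It equals $x'$ times the derivative of $\Psi$ at fixed $x$. Write $h=y-\eps$ and $x=r/h+x_1+O(h)$. By \eqref{infty}, its expansion at $\eps$ is
\begin{equation}\label{loc}
e^{i\eta}\Big(-\frac{\dot d_1}h+\frac{x_1\dot d_1-\dot d_2}r+O(h)\Big).
\end{equation}
The pole at $-\eps$ follows by reflection, and there are no others. This proves \eqref{var}. At a half-period $x'=0$, which gives \eqref{Rauch}. At a regular point, $\dot d_1=0$ forces all four endpoints to be stationary. As $(L,\eps)$ is a smooth function of the endpoints, $\dot L=\dot\eps=0$.
\end{proof}

\begin{lemma}\label{L:phys}
The set $\cR=\Theta(\cD)$ is open, and no regular point of $(0,\infty)\times(0,\pi)$ lies on its boundary. It contains the whole half-line $\eps=\eta/\nu$.
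\end{lemma}

\begin{proof}
The map $\Theta$ is continuous and injective, so $\cR$ is open. Suppose that $\Theta(a_k,b_k)$ converges to a regular point $(L,\eps)$. The cuts stay in $[-1,2]$, so $r$ stays bounded and $N\ne0$ at the limit. Hence $(a_k,b_k)\to(a,b)=E(L,\eps)$.

If $a=0$, then $X_1\to0$ off the first cut. The limit of $\Psi$ is then analytic in $x$ across that cut, hence even in $y$, and so $J(0)=0$. This is excluded, so $a>0$. Similarly $b>0$.

By Lemma \ref{L:var}, $E$ has an analytic local inverse at $(a,b)$. By \eqref{d2}, this continues $\cZ$ analytically to a neighbourhood of $(a,b)$. (A small ball in logarithmic coordinates has connected intersection with $\cD$.) Pringsheim's theorem on the ray through $(a,b)$ shows that $(a,b)\in\cD$. Thus $(L,\eps)\in\cR$.

Next we show that the half-line consists of regular points. With $c=\pi/(2L)$,
$$H'(y)=-c^2\sum_{m\in\mathbb Z}\frac{e^{-2im\theta}}{\sinh^2c(y+2\pi m)},$$
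because both sides are twisted with the same polar part. For $\eta=\nu\eps$ this gives
$$J(0)=-2ic^2\sum_m\frac{\sin\nu(\eps+2\pi m)}{\sinh^2c(\eps+2\pi m)},\qquad J(iL)=2ic^2\sum_m\frac{\sin\nu(\eps+2\pi m)}{\cosh^2c(\eps+2\pi m)}.$$
Both sums are positive by Lemma \ref{L:pos}. The substitution $y\mapsto\pi-y$ in \eqref{sol} shows that $|J(\pi)|$ and $|J(\pi+iL)|$ are the values of $|J(0)|$ and $|J(iL)|$ for the parameters $(\eta',\pi-\eps)$. Since $\eta'=\nu(\pi-\eps)$, these are nonzero too.

It remains to see that $\cR$ meets the half-line. The number $\eps/\pi$ is the harmonic measure of the second cut seen from infinity. Let $a\downarrow0$ with $b$ small and fixed. Only one-vertex maps survive, so $F_2^\bullet-(F_1^\bullet)^2\to0$ and the first cut shrinks to a point. The length of the second tends to $4\sqrt b$. So $\eps\to\pi$. By duality $\eps\to0$ when $b\downarrow0$, and by connectedness $\eps$ takes the value $\eta/\nu$.
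\end{proof}

\subsection{Expansion at the critical point}

Put $\tau=\eta-\nu\eps$, and treat $P,Q,\tau,\eta$ as independent variables near $(0,0,0,\nu\eps_c)$. The quantities $N$, $\Re C_1$, $\Im C_1$, $r$ and $x_0$ are real-analytic in them. For complex values we use the holomorphic extensions. In Steps 1 and 2, $O(\cdot)$ denotes a multiple by an analytic function. Define
$$D_1=-\frac{2\Re d_1}{I^2}-1,\qquad D_2=\frac{\Im d_1}{I^2}+\frac{\cot(\eta/\nu)}{2\nu},\qquad A=\frac{4\sin^2\eps_c}{\nu^2}.$$

\paragraph{Step 1} (first terms). At $Q=0$ we have $G=\frac12\cot\frac y2$ and $H=e^{i\nu y}(\frac12\cot\frac y2-\frac i2-ip)$, where $p=P/(1-P)$. Therefore, at $Q=0$,
\begin{align*}
N&=\nu+\frac{\sin\tau\cos(\tau+\eps)}{\sin\eps}-2p\sin^2\tau,\\
-2\Re C_1&=\nu^2+2\nu\,\frac{\sin\tau\cos(\tau+\eps)}{\sin\eps}+\frac{\sin^2\tau}{\sin^2\eps}-4\nu p\sin^2\tau,\\
\Im C_1&=-\frac{\nu\cos(2\tau+\eps)}{2\sin\eps}-\frac{\sin2\tau}{4\sin^2\eps}+\nu p\sin2\tau .
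\end{align*}
At $P=Q=\tau=0$ we have $\partial_QG=0$ and $\partial_QH=ie^{i(\nu-1)y}$. So there $\partial_QN=2\sin^2\eps$ and $\partial_Q\Re C_1=2(1-\nu)\sin^2\eps$. Substituting in \eqref{E}, with $\eps=(\eta-\tau)/\nu$, we obtain
\begin{equation}\label{D12}
D_1=\frac{\tau^2}{\nu^2}+O(\tau^3)-AQ(1+h_1),\qquad D_2=-\frac{1-\nu-2\nu p}{\nu^2}\,\tau+O(\tau^2)+O(Q),
\end{equation}
where $h_1$ is analytic and vanishes at the base point.

\paragraph{Step 2} (the string equation). By \eqref{d1}, the equations $D_1=D_2=0$ are equivalent to
$$a=\frac{I^3\varphi(\pi-\eps)}{4\nu\sin^2\eta},\qquad b=\frac{I^3\varphi(\eps)}{4\nu\sin^2\eta'},\qquad\text{where }\eps=\eta/\nu .$$
The corresponding vertex weight $w_c(\eta)=a/(bv)$ is given by \eqref{crit}, and $w_c'<0$.

Restrict to the ray, and put $t=v-v_c$. As $d_1$ is proportional to $z$, we have $1+D_1=z/z_0(v)$ with $z_0$ positive and analytic. Also $D_2=D_2^0+O(D_1)$, where
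$$D_2^0=-\frac{a\sin2\eta-b\sin2\eta'}{4(a\sin^2\eta+b\sin^2\eta')}+\frac{\cot(\eta/\nu)}{2\nu}.$$
As a function of $(w,\eta)$, this vanishes when $w=w_c(\eta)$, and $\partial_wD_2^0<0$. Hence $\partial_\eta D_2^0<0$ there. So for our fixed $w$, $D_2^0=ct+O(t^2)$ with $c>0$.

The implicit function theorem now solves \eqref{D12} for $\tau$ and $D_1$ as analytic functions of $(P,Q,t)$. At the origin $\partial_QD_1=-A$. At $Q=0$,
$$\tau=-\frac{\nu^2c\,t}{1-\nu-2\nu p}+O(t^2),\qquad D_1=\frac{\nu^2c^2t^2}{(1-\nu-2\nu p)^2}+O(t^3).$$
Let $z_\reg(v)$ be the value of $z$ at $P=Q=0$. Then
$$1-\frac z{z_\reg(v)}=AQ(1+h_2)-\frac{4\nu^3c^2}{(1-\nu)^3}\,t^2P(1+h_3),$$
with $h_2,h_3$ analytic and vanishing at the origin. Now restore $P=Q^\rho$, and set
$$\zeta=AQ,\qquad c_1=\frac{2\nu^2c\,A^{-\rho/2}}{(1-\nu)^2}.$$
Then $P=A^{-\rho}U$, and we have proved \eqref{string}. We also have
\begin{equation}\label{tau}
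\tau=-\tfrac{1-\nu}2A^{\rho/2}\lambda(1+\oo)+O(Q),\qquad \sqrt{Q/P}\,\sin\eps=\tfrac\nu2A^{\rho/2}\sigma(1+\oo).
\end{equation}
Note that $Q$ and $e^{-L}=\sqrt{PQ}$ are constant multiples of $U\sigma^2$ and $U\sigma=\sigma^\gamma$ respectively.

\paragraph{Step 3} (the solution counts maps up to $\sigma_c$). From \eqref{Four} and \eqref{sol},
\begin{equation}\label{near}
x(iL+y)=x_0-2r\sum_{j\ge1}\frac{\sin j\eps\,\cos jy}{\sinh jL},\qquad \Psi(iL+y)=r\sum_{j\in\mathbb Z}\frac{\sin(\tau-j\eps)\,e^{i(\nu+j)y}}{\sinh(\nu+j)L}.
\end{equation}
In the second series the terms $j=0$ and $j=-1$ carry factors $\sqrt P$ and $\sqrt Q$, and all others are $O(P\sqrt Q)$. Differentiating at $y=0$ and $y=\pi$ and using \eqref{tau}, we get
\begin{equation}\label{J}
\begin{aligned}
J(iL)&=i\nu(1-\nu)A^{\rho/2}\sqrt P\,\big(\sigma(1+\oo)-\lambda(1+\oo)\big),\\
J(\pi+iL)&=-ie^{i\theta}\nu(1-\nu)A^{\rho/2}\sqrt P\,\big(\sigma(1+\oo)+\lambda(1+\oo)\big).
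\end{aligned}
\end{equation}
The values $J(0)$ and $J(\pi)$ are analytic in $(P,Q,\tau,\eta)$. They are nonzero at the base point, where their moduli are $\nu\cot(\eps_c/2)$ and $\nu\tan(\eps_c/2)$.

Fix $v$ close to $v_c$, and consider the curve of points $(L,\eps)$ parametrised by $\sigma\in(0,\delta]$. If $\lambda=0$, it is regular by \eqref{J}. If $\lambda\ne0$, then \eqref{J} shows that it has exactly one non-regular point with $\sigma\ge|\lambda|/2$. At $\sigma_c$ we have $\partial_\sigma d_1=0$ and $\partial_\sigma L\ne0$. By Lemma \ref{L:var}, the non-regular point is therefore exactly $\sigma_c$. If $\lambda>0$, it is $J(iL)$ that vanishes there.

At $\sigma=\delta$, with $\delta$ small and then $\lambda$ small, $|\tau|$ is much smaller than $\sqrt{Q/P}$. By \eqref{near}, the segment joining this point to the half-line $\tau=0$ at fixed $L$ consists of regular points. Lemma \ref{L:phys} now shows that the curve lies in $\cR$ for $\sigma_c<\sigma\le\delta$. For these $\sigma$ we conclude that $z<z_c(v)$, and that \eqref{sol} describes the true generating functions.

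\paragraph{Step 4} (proof of (i) and (ii)). Apply Lemma \ref{L:var} with the dot equal to $z\partial_z$, so that $\dot d_1=d_1$. Comparing constant terms in \eqref{var} and \eqref{loc} shows that $\dot d_2$ is analytic in $(P,Q,t)$. By \eqref{d2}, so is $Y$.

Take $Q=t=0$. Then $\tau=0$, and $x(y)$, $r=I/\nu$ and $d_1$ do not depend on $P$. Moreover $\Re d_1=-I^2/2$. The right side of \eqref{var} depends on $P$ only through the term $2ip\,e^{i\nu y}\Re d_1$. By \eqref{loc}, $\dot d_2$ is a constant plus $ipI^3/\nu$. Since $ab=wvz^2$, \eqref{d2} gives, at the origin,
$$\partial_PY=-\frac{I^3}{2\nu\,wv_c\sin2\theta}<0 .$$
At the origin $\partial_Qz\ne0$ and $\partial_Pz=0$. So we may use $(P,z,v)$ as coordinates without changing this derivative. Letting $Y_\reg(z,v)$ be the value at $P=0$ gives the first formula in \eqref{YY}.

By \eqref{F1} and Lemma \ref{L:one}, $2vY^\bullet=\dot e_1^-+\dot e_1^+$. By \eqref{Rauch}, $\dot e_1^-$ is analytic in $(P,Q,t)$. For $y=iL$, \eqref{Four} turns the right side of \eqref{Rauch} into
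$$-i\sum_{j\in\mathbb Z}\frac{\Re\big(d_1e^{i(\tau-j\eps)}\big)}{\sinh(\nu+j)L}=iI^2\sqrt P\,(1+\oo).$$
Divide by $rJ(iL)$, using \eqref{J}, and absorb $\dot e_1^-$ into the numerator. This gives the second formula in \eqref{YY}. Its denominator is the bracket in $J(iL)$, so (ii) follows from Step 3.

\paragraph{Step 5} (proof of (iii)). For $s\in[0,L]$ put
\begin{align*}
\xi_1(s)&=x(iL+is),&\psi_1(s)&=\Psi(iL+is)-\Psi(iL-is),\\
\xi_2(s)&=1-x(\pi+iL+is),&\psi_2(s)&=\Psi(\pi+iL+is)-\Psi(\pi+iL-is).
\end{align*}
The $\psi_i$ are the jumps of $\Psi$ across the cuts, so they are proportional to the densities of the $\varrho_i$. Thus \eqref{Lk} reads
\begin{equation}\label{int}
\cL_k=\frac{\pm e^{-i\theta}}{16\pi^2ab\sin\eta\sin\eta'}\int_0^L\!\!\int_0^L\big(\xi_1(s)+\xi_2(s')\big)^k\,\psi_1(s)\psi_2(s')\,\xi_1'(s)\xi_2'(s')\,ds\,ds' .
\end{equation}
On the disc in (iii), $L$ is complex with $|\Im L|=O(\delta)$. Integrating along straight segments, which avoid the poles, continues \eqref{int} analytically.

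Let $B=4re^{-L}\sin\eps$. Then $B\sim\sigma^\gamma/c_4$, which defines $c_4$, and $kB\sim\varpi$. For bounded $s,s'$, \eqref{near} and \eqref{tau} give
\begin{gather*}
\xi_1(s)+\xi_2(s')=1-B(\cosh s+\cosh s'+o(1)),\qquad \xi_i'(s)=-B(\sinh s+o(1)),\\
\psi_{i}(s)=b_i\sqrt P\Big(\sigma\,\frac{\sinh(1-\nu)s}{1-\nu}+(-1)^i\lambda\,\frac{\sinh\nu s}\nu+o(\lambda)\Big),
\end{gather*}
with constants $b_i\ne0$.

We need a dominating bound. Fix a large $R$, and then take $\delta$ small. For $\Re s\le\Re L-R$, the series \eqref{near} show that $\xi_1(s)-x_0$ and $\xi_2(s)-(1-x_0)$ both equal $-B\cosh s\,(1+O(e^{-R})+o(1))$. They also give
$$|\xi_i'|\le C|B|e^{\Re s},\qquad|\psi_i|\le C|Q|^{1/2}e^{(1-\nu)\Re s}.$$
For $\Re s>\Re L-R$ these two bounds just say that $\xi_i'$ and $\psi_i$ are bounded, which follows from \eqref{sol}. In this range $\xi_i(s)$ is within $O(\delta)+o(1)$ of a point of the limiting support of $\varrho_i$, away from its right endpoint. The limiting supports satisfy $e_1^++e_2^+=1$. They also satisfy $e_1^-+e_2^->-1$, because $e_1^-+e_1^+=2vb\cZ^\bullet\ge2vb$ and $e_2^-+e_2^+\ge0$. Hence, throughout the domain of integration,
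$$|\xi_1(s)+\xi_2(s')|\le1-c|B|\big(e^{\Re s}+e^{\Re s'}\big).$$

Dominated convergence therefore applies to \eqref{int}, uniformly on the disc, and the limit factorises. We use
$$\int_0^\infty e^{-\varpi\cosh s}\,\frac{\sinh\nu s}{\nu}\,\sinh s\,ds=\frac{K_\nu(\varpi)}\varpi$$
and the same identity for $1-\nu$. We obtain a nonzero constant times
$$k^{-2}U\Big(\big(\sigma K_{1-\nu}-\lambda K_\nu\big)\big(\sigma K_{1-\nu}+\lambda K_\nu\big)+o(\lambda^2)\Big).$$
The constant is positive, since $\cL_k>0$ for real $\sigma>\sigma_c$ and $K_{1-\nu}>K_\nu$. This is (iii), and the proof of Theorem \ref{T:string} is complete. \qed

\appendix
\section{Positivity and aperiodicity}\label{A}

\begin{lemma}\label{L:pos}
Let $\nu\in(0,1/2)$, $\eps\in(0,\pi)$ and $c>0$. Let $g(y)$ be $\sinh^{-2}(cy)$ or $\cosh^{-2}(cy)$. Then
$$\sum_{m\in\mathbb Z}g(\eps+2\pi m)\sin\nu(\eps+2\pi m)>0 .$$
\end{lemma}

\begin{proof}
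By the product formulas for $\sinh$ and $\cosh$, $g$ is a completely monotone function of $y^2$. So it is a positive mixture of Gaussians $e^{-sy^2}$, and it suffices to treat one of these. Put $\omega=e^{-1/(4s)}$. Poisson summation and Jacobi's triple product give, with constants $C,C'>0$,
$$\sum_me^{-s(\eps+2\pi m)^2}e^{i\nu(\eps+2\pi m)}=C\sum_k\omega^{(k-\nu)^2}e^{ik\eps}=C'\prod_{j\ge1}\big(1+\omega^{2j-1-2\nu}e^{i\eps}\big)\big(1+\omega^{2j-1+2\nu}e^{-i\eps}\big).$$
The exponents $1-2\nu<1+2\nu<3-2\nu<\cdots$ are positive and increasing. The function $x\mapsto\arg(1+xe^{i\eps})$ increases from $0$ to $\eps/2$ on $[0,1]$. So the argument of the product is an alternating series with decreasing terms, and it lies in $(0,\pi/2)$. The imaginary part is therefore positive.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:aper}]
Take a map counted by $F_j$, with $j\ge1$. Repeatedly delete self-loops that bound a face of degree one and are not incident to the root face. The result does not depend on the order of deletion. Call it the core, and suppose it has $m$ edges. The map is recovered by inserting a noncrossing system of self-loops in each of the $2m-j$ corners outside the root face. Each inserted edge has weight $(1+v)z$ and does not affect the clusters. With $\mathsf c(z)=\sum_k\frac1{k+1}\binom{2k}k((1+v)z)^k$, we obtain
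$$F_j(z)=\mathsf c(z)^{-j}\,\widetilde F_j\big(z\,\mathsf c(z)^2\big),$$
where $\widetilde F_j$ counts cores and has nonnegative coefficients. The same holds for $F_j^\bullet$, and dually for $F_j^\dagger$.

Since $\mathsf c$ counts the one-vertex maps, $(1+v)z_c\le1/4$. So $\mathsf c$ is analytic and nonzero off $[z_c,\infty)$. The series $\widetilde F_j$ converges in the open disc of radius $z_c\mathsf c(z_c)^2$. All coefficients of $\mathsf c$ are positive, so $|z\,\mathsf c(z)^2|<z_c\mathsf c(z_c)^2$ for $|z|\le z_c$, $z\ne z_c$. This proves the first assertion.

For the second, use compactness. There are $z_0<z_c(v_c)$ and $\delta_2>0$ such that $|z\,\mathsf c(z)^2|\le z_0\mathsf c(z_0)^2$ on the stated region, for all $|v-v_c|<\delta_2$. There $F_1$ is bounded by a constant times $F_1(z_0)$. The latter is bounded for $v$ near $v_c$, because the weight of a configuration with $n$ edges changes by a factor at most $\max(1,v/v_c)^n$. The same argument applies to $F_1^\bullet$.
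\end{proof}

\end{document}
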